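\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcoro}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Lifted transvections and random elements]{Lifted transvections and random elements of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

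\begin{abstract}
Given $r$ generators of a finite group $G$, we show that a nearly uniform random element of $G$ can be produced with $O(r+\log|G|)$ group operations. In particular, every element of $G$ is computed from any generating set by a straight-line program of length $O(\log|G|)$. Both bounds are optimal. They replace the quadratic bounds of Cooperman--Dixon and of Babai--Szemer\'edi.

The proof lifts transvections along a map that identifies two vertices of a graph. We use these lifts to show that the invariant subspaces of $\ell^2(G^n)$ attached to subgroups of $G$ have almost commuting projections, uniformly in $G$. This allows us to encode the generators by a noncommutative version of Spielman's linear-size codes.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ is usually handed to an algorithm as a list of generators $g_1,\dots,g_r$, together with a way to multiply and invert. Two basic problems in this setting are to determine how many operations it takes to reach a prescribed element, and how many it takes to produce a random one. There have been three main approaches.

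\begin{enumerate}
\item (Doubling a cube.) The Reachability Lemma of Babai and Szemer\'edi \cite{BS} says that every element of $G$ is computed by a straight-line program of length at most $(1+\log_2|G|)^2$. For solvable groups, Thumm and Wei\ss{} \cite{TW} obtained length $O(\log|G|)$.
\item (Random cubes.) Babai \cite{Bab} gave the first polynomial-time generator of nearly uniform elements, with a cost of order $\log^5|G|$. An algorithm proposed by Cooperman \cite{Coo} and justified by Dixon \cite{Dix} takes $O(\log^2|G|+r\log|G|)$ operations.
\item (Product replacement.) The algorithm of \cite{CLMNO} applies random Nielsen moves to a generating tuple. Lubotzky and Pak \cite{LP} showed that property (T) for $\Aut(F_n)$ makes this walk mix quickly, and Kaluba, Kielak and Nowak \cite{KKN} proved property (T) with explicit constants. Individual entries of the tuple can be far from uniform \cite{BP}. For a variant with an accumulator, Marcinkowski and Mizerka \cite{MM} recently proved that the output is close to uniform after $O(r^2\log|G|)$ steps.
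\end{enumerate}

A group may need $\log_2|G|$ generators, so none of these bounds is better than quadratic in $\log|G|$ for general groups. The evident lower bound is linear. In this paper we close the gap for both problems.

\begin{introthm}[Theorem~\ref{thm:sampling}]\label{intro:sampling}
There are an absolute constant $C$ and a randomized algorithm with the following property. Given generators $g_1,\dots,g_r$ of a finite group $G$, a bound $B\geq|G|$ and $0<\delta<1$, it performs at most
\[C\bigl(r+\log B+\log(1/\delta)\bigr)\]
group operations, and it outputs each element of $G$ with probability between $(1-\delta)/|G|$ and $(1+\delta)/|G|$.
\end{introthm}

\begin{introthm}[Corollary~\ref{cor:reach}]\label{intro:reach}
There is an absolute constant $C$ such that every element of a nontrivial finite group $G$ is computed, from any generating set, by a straight-line program of length at most $C\log|G|$.
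\end{introthm}

The term $\log|G|$ is needed in both theorems, because $\ell$ operations applied to $1\in\Z/m\Z$ only reach residues of integers in $[-2^\ell,2^\ell]$. The term $r$ is needed because all but one of the given generators might be trivial.

The algorithm has two phases. It first computes, deterministically and with $O(r)$ operations, a longer list of generators. It then runs a random walk on $G^n$, where $n$ is an absolute constant. A step of the walk is a Nielsen move, or a multiplication of the last entry by a member of the list. We prove that this walk has a spectral gap that depends neither on $G$ nor on $r$. The next two subsections describe the ingredients.

\subsection{Lifts over a fiber}
Oh, Seo and Tranchida \cite{OST} study automorphisms of right-angled Artin groups that lift along a covering map of defining graphs. Their lift of a transvection is the product of the transvections at all vertices of a fiber \cite[Section 3.2]{OST}. Our lifts have the same form, for the map that identifies two isolated vertices. In that case the lift is conjugate, by a Nielsen move, to each of its two factors. (This relation also appears in the Formanek--Procesi proof that $\Aut(F_n)$ is not linear for $n\geq3$ \cite{FP}.)

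For a subgroup $K\leq G$, let $P_K$ be the orthogonal projection of $\ell^2(G^n)$ onto the functions that are invariant under Nielsen moves and under multiplying any entry, on either side, by elements of $K$. Comparing the lifts with their factors gives the following estimate.

\begin{introthm}[Theorem~\ref{thm:angle}]\label{intro:angle}
For every $\eps>0$ there is $n_0$ such that for all $n\geq n_0$, all finite groups $G$ and all subgroups $K,L\leq G$,
\[\|P_KP_L-P_{\gen{K,L}}\|\leq\eps.\]
\end{introthm}

Angles between invariant subspaces are a standard tool for proving spectral gaps; see \cite{DJ,EJ}. What we need from Theorem~\ref{intro:angle} is that the angle is almost right for every pair of subgroups. The projections $1-P_{\gen g}$ then behave almost like the events ``$g$ lies outside a random subgroup''.

\subsection{Error-correcting codes}
If exactly one factor of a product lies outside a subgroup, then so does the product. This is the principle behind the random subproducts of \cite{BCFLS}. It suggests replacing the generators by an error-correcting encoding of them.

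Our encoding follows the recursion of Spielman \cite{Spi}. It compresses a list by the parity checks of an expander code \cite{Tan,SS}, and it restores lost constants by a step modeled on Dinur's gap amplification \cite{Din}. We show that each step remains valid for almost commuting projections.

\subsection{Comparison with product replacement}
The walk of \cite{CLMNO,MM} stores a generating tuple, so its state space grows with $r$. Our state space is all of $G^n$ with $n$ fixed, and the stationary distribution is exactly uniform. If the encoding is omitted, the walk is slower but needs only a bounded amount of storage.

\begin{introcoro}[Corollary~\ref{cor:width}]\label{intro:width}
Every element of a nontrivial finite group $G$ is computed, from any generating set, by a straight-line program of bounded width and length $O(\log^3|G|)$. Subgroup membership in a group given by its multiplication table is decided by polynomial-size circuits of unbounded fan-in and depth $O(\log\log|G|)$.
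\end{introcoro}

The membership problem was studied in \cite{BKLM}, and the corresponding statements for solvable groups are in \cite{TW}.

\subsection{The size of the constants}
Our constants are effective but very large, and we do not propose the algorithm for practical use. The proofs do not use the classification of finite simple groups. They do use the spectral gap of \cite{KKN}, whose proof is computer-assisted. We leave the following open.

\begin{question}
\begin{enumerate}
\item Can bounded width and length $O(\log|G|)$ be achieved by the same program?
\item What is the least $n$ for which some encoding with $O(r)$ operations gives a uniform spectral gap on $G^n$?
\end{enumerate}
\end{question}

\subsection{Guide to the paper}
Section~\ref{sec:pre} fixes notation and states the two results that we quote. Section~\ref{sec:lift} studies lifted transvections, and Section~\ref{sec:angle} deduces Theorem~\ref{intro:angle}. Sections~\ref{sec:amp} and~\ref{sec:comp} give the two operations on generating lists, which are assembled in Section~\ref{sec:encode}. Theorems~\ref{intro:sampling} and~\ref{intro:reach} are proved in Section~\ref{sec:walk}. Section~\ref{sec:width} returns to the unencoded generators.

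\section{Preliminaries}\label{sec:pre}

A \emph{group operation} is a multiplication or an inversion. A \emph{straight-line program} over a set $\Sigma\subseteq G$ is a sequence in which every term is a member of $\Sigma$, the inverse of an earlier term, or the product of two earlier terms. Its \emph{length} is the number of terms. It has \emph{width} at most $w$ if it can be carried out while storing at most $w$ elements at a time, where members of $\Sigma$ may be loaded whenever they are needed.

A \emph{list} is a nonempty finite sequence in $G$, and $\gen X$ is the subgroup generated by a list $X$. We write $\avg$ for a uniform average. Hilbert spaces are real and finite-dimensional, and projections are orthogonal. For self-adjoint operators, $T\leq T'$ means that $T'-T$ is positive semidefinite.

\subsection{Moves on tuples}
Let $D=\{1,\dots,n,\bar1,\dots,\bar n\}$, with $\bar{\bar a}=a$. For $x\in G^n$ we put $x_{\bar i}=x_i^{-1}$, so that $x_a$ is defined for every $a\in D$. For $I\subseteq\{1,\dots,n\}$, let $D_I=\{i,\bar i:i\in I\}$. We use two kinds of permutations of $G^n$, each of which changes a single entry.

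\begin{description}
\item[Transvections] For $a\in D$ and $g\in G$, the map $t_a^g$ replaces $x_a$ by $x_ag$. Thus $t_{\bar i}^g$ replaces $x_i$ by $g^{-1}x_i$.
\item[Nielsen moves] For $a,b\in D$ with $b\notin\{a,\bar a\}$, the map $\nu_{b,a}$ replaces $x_b$ by $x_bx_a^{-1}$.
\end{description}

A permutation $\sigma$ acts on $\ell^2(G^n)$ by $\sigma f=f\circ\sigma^{-1}$. For $K\leq G$, let $V_K$ be the space of functions fixed by all Nielsen moves and by all $t_a^g$ with $a\in D$ and $g\in K$. Let $P_K$ be the projection onto $V_K$. Then
\[V_K\cap V_L=V_{\gen{K,L}}.\]
The space $V_1$ of the trivial subgroup consists of the Nielsen-invariant functions, and $V_G$ consists of the constants. We abbreviate $P_{\gen g}$ to $P_g$.

The $4n(n-1)$ Nielsen moves are the permutations induced by the standard symmetric generating set of $\SAut(F_n)$. Kaluba, Kielak and Nowak \cite{KKN} prove that the Laplacian of this generating set has spectral gap at least a positive constant times $n-2$, for $n\geq7$ and in every unitary representation. We only need the following consequence.

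\begin{theorem}[\cite{KKN}]\label{thm:KKN}
There is a constant $0<\lambda\leq1$ such that for all $n\geq7$, all finite groups $G$ and all $f\in\ell^2(G^n)$,
\[\frac12\sum_{\nu}\|\nu f-f\|^2\geq\lambda\|f-P_1f\|^2,\]
where the sum is over the Nielsen moves.
\end{theorem}

\subsection{Expanders}
Expander graphs of a fixed degree can be constructed in polynomial time on any number of vertices; see, for example, \cite[Section 2]{Din}. Add loops, take a power, and split the adjacency matrix into permutation matrices. This gives the following form of the result.

\begin{theorem}\label{thm:expander}
There is an integer $d_0\geq2$ such that, for every $N\geq1$, there are $d_0$ permutations of $\{1,\dots,N\}$ whose average has norm at most $1/2$ on functions of mean zero.
\end{theorem}

Taking all $s$-fold products, we obtain $d=d_0^s$ permutations $\pi_1,\dots,\pi_d$ whose average has norm at most $\theta=2^{-s}$ on functions of mean zero. Hence, for vectors $y_1,\dots,y_N$ and $y_1',\dots,y_N'$ in a Hilbert space, with means $\bar y$ and $\bar y'$,
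\begin{equation}\label{eq:mixing}
\avg_{i,j}\langle y_i,y'_{\pi_j(i)}\rangle\leq\Bigl\|\frac{\bar y+\bar y'}2\Bigr\|^2+\theta\,\avg_i\frac{\|y_i\|^2+\|y_i'\|^2}2.
\end{equation}

\section{Lifted transvections}\label{sec:lift}

\textbf{Throughout this section, $n\geq7$, and a subgroup $K$ of a finite group $G$ is fixed.}

For $A\subseteq D$, put $t_A^g=\prod_{a\in A}t_a^g$. The factors commute. We write $ab$ for the set $\{a,b\}$. If the entries $x_a$ and $x_b$ are identified, then $t_{ab}^g$ descends to the single transvection $t_a^g$. It is the lift given by the product over a fiber, as in \cite{OST}.

\begin{lemma}\label{lem:relations}
Let $\nu=\nu_{b,a}$ and $g\in G$. Then
\[\nu\, t_{ab}^g\,\nu^{-1}=t_a^g,\qquad \nu\, t_{\bar a}^g\,\nu^{-1}=t_{\bar ab}^g,\]
and $\nu$ commutes with $t_c^g$ for every $c\notin\{a,\bar a,b\}$.
\end{lemma}

\begin{proof}
The only entry changed by $\nu$ takes the value $x_bx_a^{-1}=x_bx_{\bar a}$. This value is unaffected when both $x_a$ and $x_b$ are multiplied on the right by $g$. It is multiplied on the right by $g$ when $x_{\bar a}$ is, and on the left by $g^{-1}$ when $x_b$ is. It does not involve the other entries.
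\end{proof}

Let $Q_A$ be the projection onto the functions fixed by the group $K_A=\{t_A^g:g\in K\}$. For $I\subseteq\{1,\dots,n\}$, put
\[Q^I=\prod_{a\in D_I}Q_a,\qquad Q=\prod_{a\in D}Q_a.\]

\begin{lemma}\label{lem:commute}
The projections $Q_A$ and $Q_B$ commute if $A\cap B=\emptyset$ or $A\subseteq B$. For distinct $a,b\in D$,
\[Q_aQ_b\leq Q_{ab}\leq Q_aQ_b+(1-Q_a)(1-Q_b).\]
\end{lemma}

\begin{proof}
In both cases $K_B$ normalizes $K_A$, which proves the first statement. Any two of $K_a$, $K_b$ and $K_{ab}$ generate the same group. Hence $Q_{ab}Q_a=Q_{ab}Q_b=Q_aQ_b$. So $Q_{ab}$ is the identity on the range of $Q_aQ_b$, and it vanishes on the ranges of $Q_a(1-Q_b)$ and $(1-Q_a)Q_b$.
\end{proof}

Fix a Nielsen-invariant function $u\in V_1$. For $Y\subseteq D$, define
\[m(Y)=\Bigl\|\prod_{a\in Y}(1-Q_a)\prod_{a\notin Y}Q_a\,u\Bigr\|^2.\]
These are the squared norms of pairwise orthogonal components of $u$, and
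\[\sum_{Y\neq\emptyset}m(Y)=\|u-Qu\|^2.\]
The next lemma is the main use of the lifts. It shows that little of this sum comes from small sets $Y$.

\begin{lemma}\label{lem:doubling}
If $Y\neq\emptyset$ and $a,\bar a\notin Y$, then $m(Y)\leq m(Y\cup\{a,\bar a\})$.
\end{lemma}

\begin{proof}
Choose $b\in Y$, and let $\nu=\nu_{b,a}$ and $Y'=(Y\setminus\{b\})\cup\{a\}$. Put
\[w=\prod_{c\in Y\setminus\{b\}}(1-Q_c)\prod_{c\notin Y\cup\{a,\bar a\}}Q_c\;u.\]
By Lemma~\ref{lem:relations}, $\nu$ fixes $w$ and conjugates $(1-Q_{ab})Q_{\bar a}$ to $(1-Q_a)Q_{\bar ab}$. Therefore
\[\|(1-Q_{ab})Q_{\bar a}w\|^2=\|(1-Q_a)Q_{\bar ab}w\|^2.\]
We apply Lemma~\ref{lem:commute} to both sides. Since $1-Q_{ab}\geq Q_a(1-Q_b)+(1-Q_a)Q_b$, the left side is at least $m(Y)+m(Y')$. Since $Q_{\bar ab}\leq Q_{\bar a}Q_b+(1-Q_{\bar a})(1-Q_b)$, the right side is at most $m(Y')+m(Y\cup\{a,\bar a\})$.
\end{proof}

Call a subset $\{a,b\}\subseteq D$ with $b\notin\{a,\bar a\}$ a \emph{mixed pair}.

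\begin{corollary}\label{cor:small}
The following hold.
\begin{enumerate}
\item For every $I\subseteq\{1,\dots,n\}$, we have $\|Q^Iu-Qu\|^2\leq2^{-|I|}\|u-Qu\|^2$.
\item The sum of $m(Y)$ over the mixed pairs $Y$ is at most $2^{2-n}\|u-Qu\|^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The left side is the sum of $m(Y)$ over the nonempty sets $Y$ disjoint from $D_I$. For each such $Y$ and each of the $2^{|I|}$ subsets $J\subseteq I$, Lemma~\ref{lem:doubling} gives $m(Y)\leq m(Y\cup D_J)$. The sets $Y\cup D_J$ are nonempty and pairwise distinct.

(2) Argue in the same way, with $J$ ranging over subsets of the $n-2$ indices that do not occur in $Y$. The sets $Y\cup D_J$ are again distinct, since $Y$ consists of those $c\in Y\cup D_J$ with $\bar c\notin Y\cup D_J$.
\end{proof}

The function $Qu$ need not be Nielsen-invariant. However, only mixed pairs contribute to its displacement.

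\begin{lemma}\label{lem:leak}
We have $\|Qu-P_1Qu\|^2\leq2^{4-n}\lambda^{-1}\|u-Qu\|^2$.
\end{lemma}

\begin{proof}
For $\nu=\nu_{b,a}$, consider the projections
\[Q'=Q_{ab}\prod_{c\notin\{a,b\}}Q_c,\qquad Q''=Q_{\bar ab}\prod_{c\notin\{\bar a,b\}}Q_c.\]
Lemma~\ref{lem:relations} gives $\nu Q'\nu^{-1}=Q''$, and so $\nu Q'u=Q''u$. By Lemma~\ref{lem:commute},
\[\|Q'u-Qu\|^2\leq m(\{a,b\}),\qquad\|Q''u-Qu\|^2\leq m(\{\bar a,b\}).\]
It follows that $\|\nu Qu-Qu\|^2\leq2m(\{a,b\})+2m(\{\bar a,b\})$.

As $\nu$ ranges over the Nielsen moves, each mixed pair occurs twice as $\{a,b\}$ and twice as $\{\bar a,b\}$. By Corollary~\ref{cor:small}(2),
\[\frac12\sum_\nu\|\nu Qu-Qu\|^2\leq4\cdot2^{2-n}\|u-Qu\|^2.\]
Now apply Theorem~\ref{thm:KKN}.
\end{proof}

\section{Angles between invariant subspaces}\label{sec:angle}

Put
\[\eta_n=\bigl(2^{4-n}\lambda^{-1}+2^{-\lfloor n/2\rfloor}\bigr)^{1/2}.\]
This tends to $0$, and we assume that $n\geq7$ is large enough that $\eta_n<1$. We write $Q_K^I$ for $Q^I$ when the subgroup has to be specified.

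We first show that, on Nielsen-invariant functions, $P_K$ is well approximated by averaging over $K$ in only half of the entries.

\begin{proposition}\label{prop:half}
Let $K\leq G$ and $|I|\geq\lfloor n/2\rfloor$. For every $u\in V_1$,
\begin{align}
\|Q_K^Iu-P_Ku\|&\leq\eta_n\|u-P_Ku\|,\label{eq:half1}\\
\|u-P_Ku\|&\leq(1-\eta_n)^{-1}\|u-Q_K^Iu\|.\label{eq:half2}
\end{align}
\end{proposition}

\begin{proof}
The operator $P_1Q$ is self-adjoint and positive semidefinite on $V_1$, and its eigenspace for the eigenvalue $1$ is $V_K$. Let $u\in V_1$ be a unit eigenvector with eigenvalue $c<1$. Then
\[\|Qu\|^2=c,\qquad\|u-Qu\|^2=1-c,\qquad\|Qu-P_1Qu\|^2=c-c^2.\]
Lemma~\ref{lem:leak} gives $c\leq2^{4-n}\lambda^{-1}$.

Thus every $u\in V_1$ orthogonal to $V_K$ satisfies $\|Qu\|^2\leq2^{4-n}\lambda^{-1}\|u\|^2$. By Corollary~\ref{cor:small}(1), it also satisfies
\[\|Q^Iu\|^2=\|Qu\|^2+\|Q^Iu-Qu\|^2\leq\eta_n^2\|u\|^2.\]
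For general $u\in V_1$, we apply this to $u-P_Ku$ and obtain \eqref{eq:half1}. Inequality \eqref{eq:half2} follows from \eqref{eq:half1} and the triangle inequality.
\end{proof}

Averages over different entries commute exactly, even when they use different subgroups. This is the reason for the following theorem.

\begin{theorem}\label{thm:angle}
For all subgroups $K,L\leq G$,
\[\|P_KP_L-P_{\gen{K,L}}\|\leq\eps_n,\qquad\text{where }\eps_n=\frac{\eta_n}{1-\eta_n}.\]
\end{theorem}

\begin{proof}
Split $\{1,\dots,n\}$ into two sets $I$ and $J$, each of size at least $\lfloor n/2\rfloor$. Let $v\in V_L$ and $w=P_Kv$. Since $Q_K^I$ commutes with $Q_L^J$, the function $Q_K^Iv$ is fixed by $Q_L^J$. By \eqref{eq:half1},
\[\|w-Q_L^Jw\|\leq\|w-Q_K^Iv\|\leq\eta_n\|v-w\|.\]
Applying \eqref{eq:half2} to $w$ and $L$, we get $\|w-P_Lw\|\leq\eps_n\|v-w\|$.

Now let $v$ be a unit eigenvector of $P_LP_K$ on $V_L$, with eigenvalue $c<1$. The last inequality reads $c-c^2\leq\eps_n^2(1-c)$, so $c\leq\eps_n^2$. The eigenspace for the eigenvalue $1$ is $V_{\gen{K,L}}$. Hence
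\[\|P_KP_L-P_{\gen{K,L}}\|^2=\|P_LP_KP_L-P_{\gen{K,L}}\|\leq\eps_n^2.\qedhere\]
\end{proof}

The walk will use single elements rather than the subgroups that they generate. We therefore need one more estimate, which does not depend on the order of the element.

\begin{proposition}\label{prop:cyclic}
Suppose that $n\geq8$ and $\eta_n,\eps_{n-1}\leq1/4$. For all $z\in G$ and $u\in V_1$,
\[\|u-P_zu\|\leq2\|t_n^zu-u\|.\]
\end{proposition}

\begin{proof}
For $y\in G$, let $u_y$ be the function on $G^{n-1}$ obtained from $u$ by setting $x_n=y$. We use primes for the subspaces and projections of $\ell^2(G^{n-1})$. Put $I=\{1,\dots,n-1\}$. For $a\in D_I$, the move $\nu_{a,\bar n}$ acts on the slice $x_n=y$ as $t_a^y$. Hence $u_y\in V'_{\gen y}$, and likewise $u_{yz}\in V'_{\gen{yz}}$.

Let $f_y=P'_{\gen{y,z}}u_y$ and $w=u_y-f_y$. Theorem~\ref{thm:angle} gives $\|P'_{yz}w\|\leq\frac14\|w\|$. Therefore
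\[\tfrac34\|w\|\leq\|w-P'_{yz}w\|=\|u_y-P'_{yz}u_y\|\leq\|u_y-u_{yz}\|.\]
The function $f$ on $G^n$ with slices $f_y$ is fixed by $Q^I_{\gen z}$. Summing the squares over $y$, we obtain
\[\|u-Q^I_{\gen z}u\|\leq\|u-f\|\leq\tfrac43\|t_n^zu-u\|.\]
By \eqref{eq:half2}, $\|u-P_zu\|\leq\frac{16}9\|t_n^zu-u\|$.
\end{proof}

\section{Amplification of generating lists}\label{sec:amp}

In the next three sections we use nothing about $\ell^2(G^n)$ except Theorem~\ref{thm:angle}.

\subsection{Systems of subspaces}
An \emph{$\eps$-system} for $G$ is a Hilbert space $V$, with a subspace $V_K$ for each subgroup $K\leq G$, such that the projections $P_K$ onto these subspaces satisfy
\[V_1=V,\qquad V_K\cap V_L=V_{\gen{K,L}},\qquad\|P_KP_L-P_{\gen{K,L}}\|\leq\eps.\]
By Theorem~\ref{thm:angle}, the Nielsen-invariant functions on $G^n$ form an $\eps_n$-system. If $L\leq G$, then the space $V_L$, with the subspaces $K\mapsto V_{\gen{K,L}}$, is again an $\eps$-system. We call it the \emph{restriction to $L$}.

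\textbf{From now on, $\eps\leq1/100$.} We write $\Pi_K=1-P_K$ and $\Pi_g=1-P_g$, as operators on $V$.

\begin{lemma}\label{lem:system}
Let $K,K'\leq G$, $H=\gen{K,K'}$ and $v\in V$. Put $\sigma=\|\Pi_Kv\|^2+\|\Pi_{K'}v\|^2$. Then the following hold.
\begin{enumerate}
\item $\Pi_K+\Pi_{K'}\geq(1-\eps)\Pi_H$.
\item $\Pi_g+\Pi_h+\Pi_{gh}\geq(2-2\eps)\Pi_{\gen{g,h}}$ for all $g,h\in G$.
\item $(1+\eps)\|\Pi_Hv\|^2\geq\sigma-\langle\Pi_Kv,\Pi_{K'}v\rangle$.
\item If $g\in K\cap K'$, then $\langle\Pi_Kv,\Pi_{K'}v\rangle\geq\|\Pi_gv\|^2-3\eps\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $T$ is a sum of $\ell$ projections whose pairwise products have norm at most $\eps$. Expanding $\|Tv\|^2$ gives $T^2\leq(1+(\ell-1)\eps)T$, and so $\|T\|\leq1+(\ell-1)\eps$. For (1), apply this to $P_K$ and $P_{K'}$ on the range of $\Pi_H$. For (2), apply it to $P_g$, $P_h$ and $P_{gh}$ on the range of $\Pi_{\gen{g,h}}$; any two of $g$, $h$ and $gh$ generate $\gen{g,h}$.

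For (3), use the identity
\[\Pi_K+\Pi_{K'}-\Pi_K\Pi_{K'}=\Pi_H-(P_KP_{K'}-P_H).\]
The operator in parentheses has norm at most $\eps$, and it is unchanged when multiplied by $\Pi_H$ on either side.

For (4), note first that (1) and (3) give
\[\langle\Pi_Kv,\Pi_{K'}v\rangle\geq\sigma-\frac{1+\eps}{1-\eps}\,\sigma\geq-3\eps\sigma.\]
Now let $v'=P_gv$. As $V_K$ and $V_{K'}$ lie in $V_{\gen g}$, we have orthogonal decompositions $\Pi_Kv=\Pi_gv+\Pi_Kv'$ and $\Pi_{K'}v=\Pi_gv+\Pi_{K'}v'$. Applying the last inequality to $v'$ proves (4).
\end{proof}

For a list $X=(g_1,\dots,g_N)$, put
\[A_X=\avg_i\Pi_{g_i}.\]
The kernel of $A_X$ is $V_{\gen X}$. The \emph{gap} $\gamma(X)$ is the least nonzero eigenvalue of $A_X$, or $1$ if $A_X=0$. Thus $A_X\geq\gamma(X)\Pi_{\gen X}$. We write $\gamma(X\mid L)$ for the gap in the restriction to $L$.

\begin{lemma}\label{lem:trivial}
Every list of length $N$ has gap at least $N^{-2}$.
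\end{lemma}

\begin{proof}
Halve the list repeatedly and apply Lemma~\ref{lem:system}(1). This gives
\[\sum_i\Pi_{g_i}\geq(1-\eps)^{\lceil\log_2N\rceil}\Pi_{\gen X}\geq N^{-1}\Pi_{\gen X}.\qedhere\]
\end{proof}

\begin{example}
Let $G=(\Z/2\Z)^r$. The Nielsen orbits of characters of $G^n$ correspond to the subspaces $U$ of the dual of $G$ with $\dim U\leq n$. The orbit sums are eigenvectors of $A_X$, and the eigenvalue is the proportion of members of $X$ on which $U$ is nontrivial. So if $X=(z_1,\dots,z_N)$ generates $G$, then $\gamma(X)$ is the relative distance of the binary linear code $\chi\mapsto(\chi(z_1),\dots,\chi(z_N))$. A basis of $G$ has gap $1/r$. A list with gap bounded below must be a good code.
\end{example}

\subsection{Increasing the gap}
Let $X=(g_1,\dots,g_N)$, and take the $d_1=d_0^5$ permutations $\pi_j$ of $\{1,\dots,N\}$ for which \eqref{eq:mixing} holds with $\theta=1/32$. The \emph{amplification} $X^+$ is the list of the elements
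\[g_i,\quad g_{\pi_j(i)},\quad g_ig_{\pi_j(i)}\qquad(1\leq i\leq N,\ 1\leq j\leq d_1).\]
It has length $3d_1N$, it costs $d_1N$ multiplications, and $\gen{X^+}=\gen X$.

\begin{proposition}\label{prop:amplify}
In every $\eps$-system, $\gamma(X^+)\geq\frac65\min\{\gamma(X),\frac1{10}\}$.
\end{proposition}

\begin{proof}
Let $v\in V$ and $y_i=\Pi_{g_i}v$. The mean of the $y_i$ is $A_Xv$, and $\avg_i\|y_i\|^2=\langle A_Xv,v\rangle$. Put $\kappa=(2-2\eps)/(3+3\eps)$, which is at least $0.65$. By Lemma~\ref{lem:system}(2), Lemma~\ref{lem:system}(3) and \eqref{eq:mixing},
\begin{align*}
\langle A_{X^+}v,v\rangle&\geq\kappa\Bigl(2\langle A_Xv,v\rangle-\avg_{i,j}\langle y_i,y_{\pi_j(i)}\rangle\Bigr)\\
&\geq\kappa\Bigl(\tfrac{63}{32}\langle A_Xv,v\rangle-\|A_Xv\|^2\Bigr).
\end{align*}
Since $0\leq A_X\leq1$, it follows that $A_{X^+}\geq f(A_X)$ for $f(\alpha)=0.65\,\alpha\,(\frac{63}{32}-\alpha)$.

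On $[0,\frac1{10}]$ we have $f(\alpha)\geq\frac65\alpha$. On $[\frac1{10},1]$ we have $f(\alpha)\geq\frac65\cdot\frac1{10}$, by concavity. The operators $A_X$ and $A_{X^+}$ have the same kernel, so the statement follows.
\end{proof}

The list $X^+$ does not depend on the system. In particular, the proposition applies to $\gamma(X\mid L)$ for every subgroup $L$.

\section{Compression of generating lists}\label{sec:comp}

The aim of this section is to pass from $X$ to a much shorter list $Y$ such that $\gamma(X\mid\gen Y)$ is bounded below. The members of $Y$ will be products of boundedly many members of $X$.

A family $\mathcal C$ of subsets of $\{1,\dots,d\}$ is \emph{$k$-selective} if every nonempty set of at most $k$ indices meets some member of $\mathcal C$ in exactly one point. The following standard fact goes back to Koml\'os and Greenberg \cite{KG}.

\begin{lemma}\label{lem:selective}
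For $d\geq3$ and $1\leq k\leq d$, there is a $k$-selective family with at most $40k\ln d$ members.
\end{lemma}

\begin{proof}
Let $j<2k$ be a power of $2$. Choose $\lceil9j\ln d\rceil$ random subsets, each containing every index independently with probability $1/(2j)$. A set $J$ with $j/2<|J|\leq j$ meets such a subset in exactly one point with probability at least $1/8$. There are at most $d^j$ such sets $J$, and $d^j(7/8)^{9j\ln d}<1$. So some choice works for all of them. Take the union over $j$.
\end{proof}

The \emph{checks} of a list $(h_1,\dots,h_d)$ are the products $\prod_{j\in F}h_j$ for $F\in\mathcal C$, with the factors in increasing order of index.

\begin{lemma}\label{lem:local}
Let $1\leq k<d$, and let $\mathcal C$ be $k$-selective. There is $\eps(d)>0$ such that the following holds for $\eps\leq\eps(d)$. If the checks of $(h_1,\dots,h_d)$ lie in a subgroup $L$, then, in the restriction of any $\eps$-system to $L$,
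\[\sum_{j=1}^d\Pi_{h_j}\geq k\,\Pi_{\gen{h_1,\dots,h_d}}.\]
\end{lemma}

\begin{proof}
For $J\subseteq\{1,\dots,d\}$, let $H_J$ be generated by $L$ and the $h_j$ with $j\in J$. We claim that $H_J$ contains every $h_j$ when $|J|\geq d-k$. Otherwise the set of $j$ with $h_j\notin H_J$ is nonempty and has at most $k$ elements. Some check then has exactly one factor outside $H_J$. This is impossible, as the check lies in $L$.

We work in the restriction to $L$, on the range of $\Pi_{\gen{h_1,\dots,h_d}}$. All the projections $P_{H_J}$ preserve this range, and by the claim they vanish on it when $|J|\geq d-k$. Put
\[T=\sum_j\Pi_{h_j}=d-\sum_jP_{h_j},\qquad p(\tau)=\prod_{i=k+1}^d(\tau-i).\]
Expand $p(d-s_1-\dots-s_d)$ in noncommuting variables $s_j$. Let $c_J$ be the sum of the coefficients of the monomials that involve exactly the variables indexed by $J$. By induction on $\ell$, a product of $\ell\geq1$ of the projections $P_{h_j}$, with set of indices $J$, is within $(\ell-1)\eps$ of $P_{H_J}$. Therefore
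\[\Bigl\|p(T)-\sum_Jc_JP_{H_J}\Bigr\|\leq C_d\,\eps,\]
where $C_d$ depends only on $d$.

Substituting the indicator function of a set $I$ for $(s_j)$ gives $\sum_{J\subseteq I}c_J=p(d-|I|)$. This is zero when $|I|<d-k$. Hence $c_J=0$ for $|J|<d-k$, and the whole sum $\sum_Jc_JP_{H_J}$ vanishes.

If $C_d\eps<1$, then $\|p(T)\|<1$. Since $|p(\tau)|\geq1$ for $\tau\leq k$, every eigenvalue of $T$ is larger than $k$.
\end{proof}

\begin{proposition}\label{prop:compress}
For every $M\geq2$ there are an integer $d$ and a number $\eps_*>0$ with the following property. Let $X$ be a list of length $N\geq d$. After appending fewer than $d$ copies of the identity to $X$, one can compute with at most $dN$ multiplications a list $Y$ in $\gen X$, of length at most $N/M$, such that
\[\gamma(X\mid\gen Y)\geq d^{-2}\]
in every $\eps$-system with $\eps\leq\eps_*$. The multiplications performed depend only on $M$ and $N$.
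\end{proposition}

\begin{proof}
Put $d=d_0^s$, $\theta=2^{-s}$ and $k=\lceil3\theta d\rceil$. As $s\to\infty$, we have $(k\ln d)/d\to0$. By Lemma~\ref{lem:selective}, we can fix $s$ such that $k<d$ and there is a $k$-selective family $\mathcal C$ with $|\mathcal C|\leq d/(4M)$. Let $\eps_*=\min\{\eps(d),\theta/6,1/100\}$.

Pad $X$ to length $N'd$, where $N'=\lceil N/d\rceil\leq2N/d$. Write it as $(g_{i,j})$, with $1\leq i\leq N'$ and $1\leq j\leq d$. Take permutations $\pi_1,\dots,\pi_d$ of $\{1,\dots,N'\}$ satisfying \eqref{eq:mixing}. Place $g_{i,j}$ in position $j$ of \emph{row} $i$, and in position $j$ of \emph{column} $\pi_j(i)$. Every row and every column is then a list of length $d$.

Let $Y$ consist of the checks of all rows and all columns. Its length is $2N'|\mathcal C|\leq N/M$, and each member costs at most $d$ multiplications.

We work in the restriction to $\gen Y$. Let $K_i$ and $K_i'$ be the subgroups generated by row $i$ and by column $i$, and put
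\[R=\avg_i\tfrac12\bigl(\Pi_{K_i}+\Pi_{K_i'}\bigr).\]
The operators $R$ and $A_X$ have the same kernel. Applying Lemma~\ref{lem:local} to every row and column gives
\begin{equation}\label{eq:lower}
A_X\geq\frac kdR\geq3\theta R.
\end{equation}

For the opposite estimate, fix $v$, and put $y_i=\Pi_{K_i}v$ and $y_i'=\Pi_{K_i'}v$. The element $g_{i,j}$ lies in both $K_i$ and $K'_{\pi_j(i)}$. By Lemma~\ref{lem:system}(4) and \eqref{eq:mixing},
\[\langle A_Xv,v\rangle\leq\avg_{i,j}\langle y_i,y'_{\pi_j(i)}\rangle+6\eps\langle Rv,v\rangle\leq\|Rv\|^2+2\theta\langle Rv,v\rangle.\]
Together with \eqref{eq:lower}, this shows that $R^2\geq\theta R$. So every nonzero eigenvalue of $R$ is at least $\theta$. Using \eqref{eq:lower} again, we get $\gamma(X\mid\gen Y)\geq3\theta^2\geq d^{-2}$.
\end{proof}

\section{An encoding of linear size}\label{sec:encode}

\begin{theorem}\label{thm:encode}
There are absolute constants $C$ and $\eps_*>0$ with the following property. From a list $X$ of length $N$ one can compute, with at most $CN$ group operations, a list $E(X)$ of length at most $CN$ such that $\gen{E(X)}=\gen X$ and
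\[\gamma(E(X))\geq\tfrac1{10}\]
in every $\eps_*$-system. The operations performed depend only on $N$.
\end{theorem}

\begin{proof}
We choose the constants in the following order.
\begin{itemize}
\item Let $C_1=(3d_1)^{23}$ and $M=2C_1$. As $(6/5)^{23}>63$, Proposition~\ref{prop:amplify} shows that $23$ amplifications turn a gap of at least $1/630$ into a gap of at least $1/10$. They multiply the length by $C_1$.
\item Let $d$ and $\eps_*$ be given by Proposition~\ref{prop:compress} for this $M$.
\item Choose $\ell$ with $(6/5)^\ell d^{-2}\geq1/10$, and let $C_2=2(3d_1)^\ell$.
\end{itemize}
We construct $E(X)$ by induction on $N$, with length at most $2C_1C_2N$.

If $N<d$, then $\gamma(X)\geq d^{-2}$ by Lemma~\ref{lem:trivial}. We obtain $E(X)$ by amplifying $\ell$ times.

Suppose that $N\geq d$. Pad $X$ and compute $Y$ as in Proposition~\ref{prop:compress}, and put $L=\gen Y$. By induction, the list $W=E(Y)$ has length at most $2C_1C_2N/M=C_2N$, and it satisfies
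\begin{equation}\label{eq:W}
\Pi_L\leq10A_W.
\end{equation}
Let $Z$ be obtained from the padded list $X$ by amplifying $\ell$ times. It has length at most $C_2N$. By Proposition~\ref{prop:amplify}, applied in the restriction to $L$, we have $\gamma(Z\mid L)\geq1/10$. In the original system this says
\[\tfrac1{10}\bigl(P_L-P_{\gen X}\bigr)\leq\avg_{z\in Z}\bigl(P_L-P_{\gen{z,L}}\bigr).\]
By Lemma~\ref{lem:system}(1), $P_L-P_{\gen{z,L}}\leq\Pi_{\gen{z,L}}\leq2(\Pi_z+\Pi_L)$. Combining these inequalities with \eqref{eq:W}, we obtain
\[\Pi_{\gen X}=\Pi_L+\bigl(P_L-P_{\gen X}\bigr)\leq21\Pi_L+20A_Z\leq210(A_W+A_Z).\]

Let $U$ be the concatenation of $W$ and $Z$, where the shorter list is repeated as often as possible without exceeding the length of the longer one. Then $U$ has length at most $2C_2N$, and each of its two parts makes up at least a third of it. So $A_U\geq\frac13(A_W+A_Z)$. As $\gen U=\gen X$, we conclude that $\gamma(U)\geq1/630$.

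Let $E(X)$ be obtained from $U$ by amplifying $23$ times. It has the required gap and length. Apart from the computation of $E(Y)$, we have used $O(N)$ operations. Since $Y$ has length at most $N/2$, the total is $O(N)$.
\end{proof}

\section{Random elements and short programs}\label{sec:walk}

\textbf{From now on, $n\geq8$ is a fixed absolute constant such that $\eps_n\leq\eps_*$ and $\eta_n,\eps_{n-1}\leq1/4$.} Gaps are taken in the system of Nielsen-invariant functions on $G^n$.

Let $Z$ be a list that generates $G$. The \emph{$Z$-walk} on $G^n$ takes the following steps.
\begin{itemize}
\item With probability $1/2$, it stays where it is.
\item With probability $1/4$, it applies a uniformly random Nielsen move.
\item With probability $1/4$, it replaces $x_n$ by $x_nz^{\pm1}$, where the member $z$ of $Z$ and the sign are uniformly random.
\end{itemize}
A step costs at most two group operations. The transition operator $\mathcal W$ is symmetric and positive semidefinite.

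\begin{proposition}\label{prop:walk}
The $Z$-walk has spectral gap at least $\beta=\lambda\gamma(Z)/(528n^2)$. Consequently, for all $x,y\in G^n$ and $T\geq0$,
\[\bigl|\mathcal W^T(x,y)-|G|^{-n}\bigr|\leq e^{-\beta T}.\]
\end{proposition}

\begin{proof}
Let $f$ have mean zero, and put
\[a=\avg_\nu\|\nu f-f\|^2,\qquad b=\avg_{z\in Z}\|t_n^zf-f\|^2.\]
Then $\langle(1-\mathcal W)f,f\rangle=(a+b)/8$. Write $f=u+w$ with $u=P_1f$. Theorem~\ref{thm:KKN} gives $\|w\|^2\leq2n^2a/\lambda$.

The function $u$ is orthogonal to the constants, which form $V_{\gen Z}$. By Proposition~\ref{prop:cyclic},
\[\gamma(Z)\|u\|^2\leq\avg_{z\in Z}\|\Pi_zu\|^2\leq4\avg_{z\in Z}\|t_n^zu-u\|^2\leq8b+32\|w\|^2.\]
Therefore
\[\gamma(Z)\|f\|^2\leq8b+33\|w\|^2\leq\frac{66n^2}\lambda(a+b)=\frac{528n^2}\lambda\langle(1-\mathcal W)f,f\rangle.\]
This proves the first statement. The second follows because $\mathcal W$ has norm at most $1-\beta$ on functions of mean zero.
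\end{proof}

\begin{theorem}\label{thm:sampling}
Let $X=(g_1,\dots,g_r)$ generate a finite group $G$, and let $B\geq|G|$ and $0<\delta<1$. Run the $E(X)$-walk from $(1,\dots,1)$ for
\[T=\Bigl\lceil\frac{5280n^2}\lambda\bigl(n\ln B+\ln(1/\delta)\bigr)\Bigr\rceil\]
steps, and output $x_1$. Then each element of $G$ is output with probability between $(1-\delta)/|G|$ and $(1+\delta)/|G|$. The total number of group operations is $O(r+\log B+\log(1/\delta))$.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:angle} and~\ref{thm:encode}, the list $E(X)$ generates $G$, has gap at least $1/10$, and costs $O(r)$ operations. The identity is computed as $g_1g_1^{-1}$. By Proposition~\ref{prop:walk}, the probability of ending at any given tuple differs from $|G|^{-n}$ by at most $\delta|G|^{-n}$. Summing over the tuples with a given first entry proves the estimate. The walk costs at most $2T$ operations.
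\end{proof}

\begin{corollary}\label{cor:reach}
Let $\Sigma$ generate a nontrivial finite group $G$. Every element of $G$ is computed by a straight-line program over $\Sigma$ of length $O(\log|G|)$, with an absolute implied constant.
\end{corollary}

\begin{proof}
Choose members of $\Sigma$ one at a time, each outside the subgroup generated by the previous ones. This gives a generating list $X$ of length $r\leq\log_2|G|$. Apply Theorem~\ref{thm:sampling} with $B=|G|$ and $\delta=1/2$. Every element is output with positive probability, and a run that outputs it is a straight-line program of the required length.
\end{proof}

\section{The original generators revisited}\label{sec:width}

The encoded list has to be stored. If we walk with the original generators instead, then only the current tuple has to be stored.

\begin{corollary}\label{cor:width}
Let $\Sigma$ be a subset of a finite group $G$, and suppose that $K=\gen\Sigma$ is nontrivial.
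\begin{enumerate}
\item Every element of $K$ is computed by a straight-line program over $\Sigma$ of width $n+O(1)$ and length $O(\log^3|K|)$.
\item Given the multiplication table of $G$, the set $\Sigma$ and an element $g$, circuits of unbounded fan-in, size $|G|^{O(1)}$ and depth $O(\log\log|G|)$ decide whether $g\in K$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Choose a list $X$ in $\Sigma$ that generates $K$ and has length $r\leq\log_2|K|$. By Lemma~\ref{lem:trivial}, its gap in the system on $K^n$ is at least $r^{-2}$. By Proposition~\ref{prop:walk}, the $X$-walk can go from $(1,\dots,1)$ to any point of $K^n$ in $O(r^2\log|K|)$ steps. Each step needs the current tuple and a bounded number of further elements.

(2) Consider the graph on $G^n$ whose edges are given by the Nielsen moves and by the maps $t_n^z$ with $z\in\Sigma^{\pm1}$, with a loop at every vertex. Its adjacency matrix is computed from the input in constant depth. The component of $(1,\dots,1)$ is $K^n$, and it has diameter $O(\log^3|G|)$ by the proof of (1). So $O(\log\log|G|)$ Boolean squarings of the matrix, each of constant depth, decide whether $(g,1,\dots,1)$ lies in this component.
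\end{proof}

\end{document}
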